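# Essential self-adjointness and spectral decomposition on all quotients of reductive symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=G/H$ be a reductive homogeneous space and let $\Gamma\subset G$ be any discrete group acting freely and properly on $X$. We prove that the pseudo-Riemannian Laplacian of $\Gamma\backslash X$ is essentially self-adjoint. If $X$ is symmetric, the same holds for every formally self-adjoint invariant differential operator, and $L^2(\Gamma\backslash X)$ has a unique joint spectral decomposition. This answers a question of Kassel and Kobayashi. We answer a second question of theirs negatively: there is a closed anti-de Sitter 3-manifold with infinitely many nonzero $L^2$-eigenspaces containing no nonzero smooth function. We also show that arbitrarily small deformations of closed anti-de Sitter 3-manifolds with discrete spectrum can have absolutely continuous spectrum.

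## 1. Introduction

### 1.1. The problem and previous results

Let $X=G/H$, with $G$ a real reductive group and $H$ reductive in $G$. Let $\Gamma\subset G$ be discrete, acting freely and properly on $X$, and put $Y=\Gamma\backslash X$. The algebra $\mathbf D(X)$ of $G$-invariant differential operators acts on $C_c^\infty(Y)$ and contains the pseudo-Riemannian Laplacian $\Box$. In general $\Box$ is neither elliptic nor semibounded, $G$ does not act on $Y$, and $L^2(Y)$ is not a subspace of $L^2(\Gamma\backslash G)$.

Kassel and Kobayashi posed the problem of finding a spectral theory on $L^2(Y)$ and singled out three questions ([KK20, §1]; see also [KK25, Ch. 1] and [Ko]).

* **(Q1)** Is $\Box$ essentially self-adjoint on $C_c^\infty(Y)$? (Since $\Box$ is real, some self-adjoint extension exists; the issue is uniqueness.)
* **(Q2)** Are smooth, or even analytic, functions dense in each joint $L^2$-eigenspace?
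* **(Q3)** If $Y$ is compact, is $L^2(Y)$ a Hilbert sum of joint eigenspaces?

Outside the Riemannian case, the best previous results known to me are these.

* Van den Ban [vdB] proved essential self-adjointness of invariant operators when $X$ is symmetric and $\Gamma$ is trivial.
* Kassel and Kobayashi [KK25] answered (Q1)–(Q3) affirmatively for certain *standard* quotients. They assume that $G$ is simple and that $\Gamma$ lies in a reductive subgroup $L$ acting properly on $X$, with $X_{\mathbb C}$ spherical under $L_{\mathbb C}$. They also treat (Q1) and (Q2) for certain standard quotients of group manifolds.
* Mehdi and Olbrich [MO] proved essential self-adjointness and obtained the spectral decomposition for compact standard quotients of their "Type I". They did the same for a Type II family modelled on $PSL_2(\mathbb R)\times PSL_2(\mathbb R)$. That family has continuous spectrum, so (Q3) fails in dimension six and rank two.
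* For possibly non-standard quotients, Kassel and Kobayashi [KK16] constructed $L^2$-eigenfunctions by Poincaré series, under a rank condition and a sharpness condition on $\Gamma$.

These results leave (Q1) and (Q2) open even for closed non-standard anti-de Sitter 3-manifolds. In higher rank, the existence of a joint spectral decomposition was also open [MO, §1.3].

### 1.2. Setting

A *reductive group* here is a Lie group $G$ with the following data:

* a Cartan decomposition $G=K\exp\mathfrak p$ with $K$ compact, and the Cartan involution $\theta(k\exp U)=k\exp(-U)$;
* an $\mathrm{Ad}(G)$-invariant symmetric form $B$ on $\mathfrak g$, negative definite on $\mathfrak k$ and positive definite on $\mathfrak p=\mathfrak k^\perp$.

This includes linear reductive groups and connected semisimple groups with finite centre.

Let $X$ be any manifold with a smooth $G$-action preserving a smooth positive density. Let $\Gamma\subset G$ be discrete, acting freely and properly on $X$, and put $Y=\Gamma\backslash X$.

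Write $(\pi(g)f)(x)=f(g^{-1}x)$ and $\mathbf Z(X)=\pi\big(U(\mathfrak g_{\mathbb C})^G\big)$. This is a central subalgebra of $\mathbf D(X)$, stable under formal adjoints. Call $D\in\mathbf D(X)$ *integral* if it satisfies a monic polynomial equation with coefficients in $\mathbf Z(X)$. Two standard facts supply the main examples.

1. On a reductive homogeneous space $G/H$, the Laplacian of the metric induced by $B$ is the image of the Casimir element. Hence $\Box\in\mathbf Z(X)$.
2. If $G$ is connected and $G/H$ is a reductive symmetric space, then $\mathbf D(X)$ is a finitely generated commutative algebra and a finite $\mathbf Z(X)$-module. Hence all its elements are integral. This follows from the Harish-Chandra isomorphism; see [vdB, He], and [Kn] for the extension to spherical spaces.

### 1.3. New results

**Theorem 1.** *Every formally self-adjoint integral $D\in\mathbf D(X)$ is essentially self-adjoint on $C_c^\infty(Y)\subset L^2(Y)$. In particular, this holds for the Laplacian on every quotient of a reductive homogeneous space, and for every formally self-adjoint invariant operator on every quotient of a symmetric space as in (2).*

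The group $\Gamma$ need not be standard, sharp, cocompact or finitely generated, so this settles (Q1). Compact quotients of reductive homogeneous spaces are geodesically complete. Theorem 1 therefore also confirms, for all their Laplacians, the conjecture of Colin de Verdière and Le Bihan [CL] that classical and quantum completeness are equivalent.

**Theorem 2.** *Let $\mathcal A\subset\mathbf D(X)$ be a finitely generated commutative unital algebra of integral operators, stable under formal adjoints; for example, $\mathcal A=\mathbf D(X)$ in case (2). Let $\widehat{\mathcal A}$ be the set of its characters that are real on formally self-adjoint elements.*

*(a) There is a unique projection-valued measure $E$ on $\widehat{\mathcal A}$, acting on $L^2(Y)$, such that $\overline D=\int\chi(D)\,dE(\chi)$ for all formally self-adjoint $D\in\mathcal A$.*

*(b) There are a measure $\mu$ on $\widehat{\mathcal A}$ and linear maps $F_\chi:C_c^\infty(Y)\to C^{-\infty}(Y)$ such that, for all $D\in\mathcal A$ and $\varphi,\psi\in C_c^\infty(Y)$,*
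$$DF_\chi\varphi=\chi(D)F_\chi\varphi,\qquad \langle F_\chi\varphi,\varphi\rangle\ge0,\qquad \langle\varphi,\psi\rangle_{L^2(Y)}=\int\langle F_\chi\varphi,\psi\rangle\,d\mu(\chi).$$

We do not compute $\mu$ in general.

The remaining theorems concern closed anti-de Sitter 3-manifolds. Here $\mathbf D(X)=\mathbb C[\Box]$, and $\Box$ is normalised as in §5.

**Theorem 3.** *There is a closed anti-de Sitter 3-manifold $M$ such that, for every sufficiently large integer $k$, the space $\{v\in L^2(M):\Box v=k(k-1)v\}$ is nonzero and contains no nonzero smooth function.*

Thus (Q2) has a negative answer in both its smooth and its analytic form.

**Theorem 4.** *Let $\Lambda\subset PSL_2(\mathbb R)$ be a torsion-free cocompact lattice. There are $\delta>0$ and a deformation $M_\varepsilon$ of the anti-de Sitter manifold $M_0=\Lambda\backslash PSL_2(\mathbb R)$ such that, for all small $\varepsilon>0$, the absolutely continuous spectrum of $\Box$ on $M_\varepsilon$ contains $[-\delta,0]$.*

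Since $L^2(M_0)$ is a sum of eigenspaces, (Q3) fails already in Lorentzian signature and rank one, and discreteness is unstable under deformation.

### 1.4. Method

The starting point is the mass oscillation method of Finster and Much [FM], which adapts work of Finster and Reintjes [FR]. They superpose solutions of $(\Box+m^2)\phi_m=0$ over the mass $m$ to obtain decay at infinity. Given a boundedness condition and the symmetry of the mass operator, they then decompose the spacetime $L^2$ product over the mass. Theorem 2(b) is a decomposition of this kind.

We form such superpositions on $X$, with weights $\int\eta(t)\cos(mt)\,dt$ for $\eta\in C_c^\infty(\mathbb R)$. For $K$-finite data the resulting packets have compact support, so they can be summed over any $\Gamma$. The use of finite propagation speed for such purposes goes back to Chernoff [Ch] and Cheeger–Gromov–Taylor [CGT].

The obstacle is boundedness, because the orbit counting function of $\Gamma$ on $X$ can grow arbitrarily fast [Ka]. We show that *in mean square* it always grows at most exponentially. Theorem 4 is also proved by superposing solutions of different masses. Theorem 3 uses a separate complex-analytic argument.

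## 2. A mean-square bound for every discontinuous group

Give $G/K$ the Riemannian metric induced by $B$, and put $|g|=d(eK,gK)$. This function is proper, subadditive and bi-$K$-invariant, and $|g^{-1}|=|g|$. The group $G$ is unimodular. By volume comparison there is $\omega>0$ such that the sets $G_R=\{|g|\le R\}$ satisfy $\operatorname{vol}(G_R)\le Ce^{\omega R}$.

For $f\in C_c(X)$ define
$$Pf=\sum_{\gamma\in\Gamma}\pi(\gamma)f\in C_c(Y).$$
The map $P$ preserves positivity, commutes with $\mathbf D(X)$, and maps $C_c^\infty(X)$ onto $C_c^\infty(Y)$. Unfolding gives
$$\langle Pf,Ph\rangle_{L^2(Y)}=\int_X(Pf)\,\overline h=\sum_{\gamma\in\Gamma}\langle\pi(\gamma)f,h\rangle_{L^2(X)}.\tag{2.1}$$
The last sum is finite by properness.

**Proposition 5.** *For each $f\in C_c(X)$ there is $C_f$ such that*
$$\|P\pi(g)f\|_{L^2(Y)}\le C_f\,e^{\omega|g|}\qquad\text{for all }g\in G.$$

*Proof.* We use Gelfand's observation that compactly supported bi-$K$-invariant measures on $G$ commute under convolution. Indeed, the anti-automorphism $g\mapsto\theta(g)^{-1}$ preserves every double coset $KgK$, so it fixes every such measure.

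Put $f_0=\sup_{y\in G_1}|\pi(y)f|$. This is a nonnegative $K$-invariant element of $C_c(X)$. Let
$$A_R=\int_{G_R}\pi(g)\,dg,\qquad \Pi=\int_K\pi(k)\,dk,$$
where $dk$ has total mass one. Both operators are self-adjoint on $L^2(X)$, and $\Pi A_R=A_R$. By Gelfand's observation, $A_R$ commutes with $\Pi\pi(\gamma)\Pi$. Hence, for every $\gamma\in\Gamma$,
$$\langle\pi(\gamma)A_Rf_0,A_Rf_0\rangle=\langle\Pi\pi(\gamma)\Pi A_Rf_0,A_Rf_0\rangle=\langle\pi(\gamma)f_0,A_R^2f_0\rangle .$$
Summing over $\gamma$ and using (2.1),
$$\|PA_Rf_0\|^2_{L^2(Y)}=\int_X(Pf_0)\,A_R^2f_0\le\|Pf_0\|_\infty\,\|f_0\|_{L^1(X)}\operatorname{vol}(G_R)^2.\tag{2.2}$$
Here $\|Pf_0\|_\infty<\infty$ because $Pf_0\in C_c(Y)$.

Since $G_1=G_1^{-1}$, we have $|f|\le\pi(y)f_0$ for all $y\in G_1$. Therefore
$$\operatorname{vol}(G_1)\,|\pi(g)f|\le\int_{G_1}\pi(gy)f_0\,dy\le A_{|g|+1}f_0 .$$
Apply $P$ and use (2.2). ∎

For $b\in C_c(G)$ put $\|b\|_\omega=\int|b(g)|e^{\omega|g|}dg$. Proposition 5, Minkowski's inequality and subadditivity give
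$$\|P\pi(b)^nf\|_{L^2(Y)}\le C_f\|b\|_\omega^n\qquad(n\ge1).\tag{2.3}$$
The following classical lemma will remove the dependence of the constant on $f$.

**Lemma 6.** *Let $S:\mathcal D\to\mathcal D$ be a symmetric operator on an inner product space. Suppose that for each $\varphi\in\mathcal D$ there is $C_\varphi$ with $\|S^n\varphi\|\le C_\varphi N^n$ for all $n\ge1$. Then $\|S\|\le N$.*

*Proof.* If $\|\varphi\|=1$, then $\|S^n\varphi\|^2=\langle S^{2n}\varphi,\varphi\rangle\le\|S^{2n}\varphi\|$. Thus $\|S\varphi\|\le\|S^{2^j}\varphi\|^{2^{-j}}\le C_\varphi^{2^{-j}}N$. Let $j\to\infty$. ∎

## 3. Proof of Theorem 1

### 3.1. Compactly supported mass packets

The action $\pi$ on $C_c^\infty(X)$ extends to the convolution algebra of compactly supported distributions on $G$. This algebra contains $U(\mathfrak g_{\mathbb C})$ as the distributions supported at $e$. All the resulting operators commute with $\mathbf D(X)$.

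Choose orthonormal bases $(U_i)$ of $(\mathfrak p,B)$ and $(V_j)$ of $(\mathfrak k,-B)$. Put
$$\Omega_K=\sum V_j^2,\qquad \Omega=\sum U_i^2-\Omega_K,\qquad \Delta_G=\sum U_i^2+\Omega_K .$$
Thus $\Omega$ is the Casimir element. For $\tau\ge0$ let
$$\mathcal C_\tau=\{f\in C_c^\infty(X):\pi(\Omega_K)f=-\tau f\},\qquad \mathcal D_\tau=P\mathcal C_\tau .$$
Both spaces are stable under $\mathbf D(X)$, and
$$\pi(\Omega)=\pi(\Delta_G)+2\tau\quad\text{on }\mathcal C_\tau.\tag{3.1}$$

By the Peter–Weyl theorem, every $f\in C_c^\infty(X)$ is a uniform limit of elements of $\sum_\tau\mathcal C_\tau$ supported in $K\cdot\operatorname{supp}f$. Hence $\sum_\tau\mathcal D_\tau$ is dense in $L^2(Y)$. The spaces $\mathcal D_\tau$ need not be mutually orthogonal.

Fix $\tau$. The operator $a\mapsto\Delta_G*a$ is the Laplace–Beltrami operator of a right-invariant, hence complete, Riemannian metric on $G$. By the standard theory of the wave equation, the problem
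$$\partial_t^2w_t=\Delta_G*w_t+2\tau w_t,\qquad w_0=\delta_e,\qquad \partial_tw_t|_{t=0}=0$$
has a unique distributional solution. It is smooth in $t$, continuous in $t$ with values in one fixed local Sobolev space, and supported in the closed ball of radius $|t|$ about $e$. By uniqueness, $w_t$ is even in $t$ and invariant under conjugation by $K$.

Consequently $W(t)=\pi(w_t)$ commutes with $\pi(K)$ and preserves $\mathcal C_\tau$. For $f\in\mathcal C_\tau$, the curve $t\mapsto W(t)f$ is smooth in $C_c^\infty(X)$, and (3.1) gives
$$\partial_t^2W(t)f=\pi(\Omega)W(t)f.\tag{3.2}$$
Thus $W(t)$ plays the role of multiplication by $\cos(mt)$, where $m^2=-\Omega$.

For real $\eta\in C_c^\infty(\mathbb R)$ put $b_\eta=\int\eta(t)w_t\,dt$. Integration by parts gives $(\Delta_G+2\tau)^n*b_\eta=b_{\eta^{(2n)}}$, and these distributions lie in the same Sobolev space for all $n$. Elliptic regularity gives $b_\eta\in C_c^\infty(G)$.

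**Lemma 7.** *The formula $T_\eta(Pf)=P\pi(b_\eta)f$, for $f\in\mathcal C_\tau$, defines a symmetric operator $T_\eta:\mathcal D_\tau\to\mathcal D_\tau$ that commutes with $\mathbf D(X)$.*

*Proof.* For $f,h\in\mathcal C_\tau$ let $F(s,t)=\langle PW(s)f,PW(t)h\rangle$. By (3.2) and the formal self-adjointness of the Casimir operator on $C_c^\infty(Y)$, we have $\partial_s^2F=\partial_t^2F$. The function $F$ is even in each variable, so d'Alembert's formula gives
$$F(0,t)=\tfrac12\big(F(t,0)+F(-t,0)\big)=F(t,0).$$
Integrating against $\eta$ yields
$$\langle P\pi(b_\eta)f,Ph\rangle=\langle Pf,P\pi(b_\eta)h\rangle.$$
If $Pf=0$, taking $h=\pi(b_\eta)f$ shows that $P\pi(b_\eta)f=0$. So $T_\eta$ is well defined and symmetric. It commutes with $\mathbf D(X)$ because $P$ and $\pi(b_\eta)$ do. ∎

**Lemma 8.** *If $D\in\mathbf D(X)$ is integral and formally self-adjoint, then $DT_\eta$ is bounded on $\mathcal D_\tau$ for the norm of $L^2(Y)$. In particular, $T_\eta$ is bounded.*

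*Proof.* Write $T=T_\eta$ and $S=DT$. By Lemma 7, $S$ is symmetric on $\mathcal D_\tau$.

Suppose first that $D=\pi(z)\in\mathbf Z(X)$. Then $S^nPf=P\pi(z*b_\eta)^nf$, and $z*b_\eta\in C_c^\infty(G)$. By (2.3) and Lemma 6, $S$ is bounded. Taking $z=1$ shows that $T$ is bounded.

In general, write $D^r=\sum_{j<r}Z_jD^j$ with $Z_j\in\mathbf Z(X)$. Averaging this identity with its formal adjoint, we may assume that each $Z_j$ is formally self-adjoint. By the first case, the operators $Q_j=(Z_jT)T^{r-j-1}$ are bounded. Moreover,
$$S^{n+r}=\sum_{j<r}Q_jS^{n+j}\qquad(n\ge0).$$
Induction gives $\|S^n\varphi\|\le C_\varphi N^n$ with $N=1+\sum_j\|Q_j\|$. Apply Lemma 6 again. ∎

### 3.2. The deficiency spaces vanish

Let $D$ be as in Theorem 1. Fix a sign, and let $v\in L^2(Y)$ be orthogonal to $(D\pm i)C_c^\infty(Y)$. We must show that $v=0$.

Fix $\tau$ and $\eta$. Let $\mathcal H_\tau$ be the closure of $\mathcal D_\tau$, and let $v_\tau$ be the orthogonal projection of $v$ to $\mathcal H_\tau$. By Lemmas 7 and 8, $T_\eta$ and $DT_\eta$ extend to commuting bounded self-adjoint operators $T$ and $S$ on $\mathcal H_\tau$. For $\varphi\in\mathcal D_\tau$ we have $T^2\varphi\in\mathcal D_\tau\subset C_c^\infty(Y)$, so
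$$0=\langle(D\pm i)T^2\varphi,v\rangle=\langle(ST\pm iT^2)\varphi,v_\tau\rangle .$$
Let $\varphi\to v_\tau$. Since $\langle STv_\tau,v_\tau\rangle$ is real, taking imaginary parts gives $Tv_\tau=0$. Thus, for all $f\in\mathcal C_\tau$,
$$\int\eta(t)\langle PW(t)f,v\rangle\,dt=\langle TPf,v_\tau\rangle=0 .$$

As $\eta$ is arbitrary and $W(0)f=f$, we obtain $\langle Pf,v\rangle=0$. So $v$ is orthogonal to every $\mathcal D_\tau$, and $v=0$ by density. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

We use Nelson's theorem [Ne, Cor. 9.2]: if two symmetric operators $A_1,A_2$ preserve a dense domain and commute on it, and $A_1^2+A_2^2$ is essentially self-adjoint on that domain, then their closures are self-adjoint and have commuting spectral measures.

Choose formally self-adjoint generators $D_1,\dots,D_r$ of $\mathcal A$. Theorem 1 applies to each $D_i^2+D_j^2$. Hence the closures $\overline{D_i}$ have a joint spectral measure $E$ on $\mathbb R^r$.

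For any polynomial $p$, the closed operator $\int p\,dE$ extends $p(D_1,\dots,D_r)|_{C_c^\infty(Y)}$. If $p(D_1,\dots,D_r)=0$, it follows that $E$ is supported in $\{p=0\}$. The common real zero set of these polynomials is $\widehat{\mathcal A}$, embedded in $\mathbb R^r$ by $\chi\mapsto(\chi(D_i))_i$.

For formally self-adjoint $D\in\mathcal A$, the operator $\int\chi(D)\,dE$ is a self-adjoint extension of $D$. By Theorem 1 it equals $\overline D$. The operators $\overline{D_i}$ determine $E$, which proves (a).

For (b), write $L^2(Y)=\int^\oplus\mathcal H_\chi\,d\mu(\chi)$ according to $E$. The space $C_c^\infty(Y)$ is separable, nuclear and continuously embedded in $L^2(Y)$. The nuclear spectral theorem [Ma] therefore gives continuous linear maps $\mathcal F_\chi:C_c^\infty(Y)\to\mathcal H_\chi$ such that each $\varphi$ is represented by the section $\chi\mapsto\mathcal F_\chi\varphi$.

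By (a), separability and continuity, we have $\mathcal F_\chi D=\chi(D)\mathcal F_\chi$ for all $D\in\mathcal A$ and all $\chi$ outside one null set. Put $\mathcal F_\chi=0$ on that set, and define $F_\chi$ by
$$\langle F_\chi\varphi,\psi\rangle=\langle\mathcal F_\chi\varphi,\mathcal F_\chi\psi\rangle_{\mathcal H_\chi}.$$
The three assertions of (b) follow. ∎

## 5. Closed anti-de Sitter 3-manifolds

From now on $X=PSU(1,1)\cong PSL_2(\mathbb R)$, and $G=X\times X$ acts by $(g,b)\cdot x=gxb^{-1}$. The group $X$ acts on the unit disc $\mathbb D$. We give $\mathbb D$ the metric of curvature $-1$, with Laplacian $\Delta=(1-|z|^2)^2\partial_z\partial_{\bar z}$. For $g\in X$ we now write $|g|=d(0,g(0))$. Put
$$R_\vartheta(z)=e^{i\vartheta}z,\qquad a_t(z)=\frac{z+\tanh(t/2)}{1+z\tanh(t/2)} .$$

We scale the bi-invariant Lorentzian metric of $X$ so that $\Box$ acts as $\Delta$ on functions of $g(0)$. The operator $\Box$ is invariant under translations, inversion and automorphisms of $X$.

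Let $\Sigma=\Lambda\backslash\mathbb D$ be a closed hyperbolic surface, with $\Lambda\subset X$, and let $\rho:\Lambda\to X$ be a homomorphism. Suppose there is an $\ell$-Lipschitz map $f_\rho:\mathbb D\to\mathbb D$ with $\ell<1$ and $f_\rho\circ\gamma=\rho(\gamma)\circ f_\rho$. Then
$$\gamma\cdot x=\gamma x\rho(\gamma)^{-1}$$
is a free, proper and cocompact action of $\Lambda$ on $X$ [Sa, GK]. Indeed, sending $x$ to the unique fixed point of the contraction $x\circ f_\rho$ defines a continuous, proper, equivariant map $X\to\mathbb D$.

We denote the quotient by $M_\rho$ and identify functions on it with invariant functions on $X$.

## 6. Proof of Theorem 3

We associate to a smooth eigenfunction a holomorphic section on a disc bundle, and show that it is smooth up to the boundary. We then show that this forces it to vanish. Related rigidity on Levi-flat boundaries of disc bundles was found by Adachi [Ad].

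### 6.1. The manifold

We use a manifold obtained from a branched covering, as in Salein [Sa].

**Lemma 9.** *There is a nonconstant holomorphic map $\Sigma\to\Sigma'$ of closed hyperbolic surfaces with Lipschitz constant $\ell<1/2$.*

*Proof.* Fix $\Sigma'$. Let $\Sigma_n\to\Sigma'$ be a double cover branched over a $1/n$-dense finite set of even cardinality. Suppose all these maps have Lipschitz constant at least $1/2$.

Then they have lifts $f_n:\mathbb D\to\mathbb D$ with $f_n(0)=0$ and $|f_n'(0)|\ge1/2$. There are also points $\zeta_n\to0$ all of whose $f_n$-preimages are critical. By Montel's theorem a subsequence converges to some $f_\infty$, and $f_\infty'(0)\ne0$. By Hurwitz's theorem there are $z_n\to0$ with $f_n(z_n)=\zeta_n$. Then $0=f_n'(z_n)\to f_\infty'(0)$, a contradiction. ∎

Fix such a map, and lift it to a holomorphic $f:\mathbb D\to\mathbb D$ with $f(0)=0$. Then $f\circ\gamma=\sigma_\gamma\circ f$ for a homomorphism $\sigma:\Lambda\to X$.

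For $b\in X$ put $\bar b(z)=\overline{b(\bar z)}$. Set $\rho(\gamma)=\overline{\sigma_\gamma}$ and $f_\rho(z)=\overline{f(z)}$, and let $M=M_\rho$. We have
$$|\rho(\gamma)|\le\ell|\gamma|,\qquad \kappa:=\frac{\ell}{1-\ell}<1 .$$

### 6.2. Weights

A function $F$ on $X$ has *weight $n$* if $F(gR_\vartheta)=e^{in\vartheta}F(g)$. Equivalently, $F(g)=g'(0)^n\phi(g(0))$ for a function $\phi$ on $\mathbb D$.

The Maass operators $E_\pm$ are left-invariant complex vector fields that change the weight by $\pm1$. One has $E_-F=0$ exactly when $\phi$ is holomorphic, and
$$\Box=E_+E_-+n(n-1)\quad\text{in weight }n.\tag{6.1}$$

**Lemma 10.** *Let $k\ge2$ be an integer. Let $F$ be smooth, bounded and of weight $n$, with $\Box F=k(k-1)F$. If $|n|<k$, then $F=0$. If $n=k$, then $E_-F=0$.*

*Proof.* The function $F$ is an eigenfunction of the left-invariant elliptic operator $\Box+2\partial_\vartheta^2$. Interior estimates show that $E_-F$ is bounded.

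If $n=0$, regard $F$ as a function on $\mathbb D$. Its mean over the circle of radius $t$ about $z$ is $F(z)P_{k-1}(\cosh t)$, where $P_{k-1}$ is the Legendre polynomial. Boundedness forces $F(z)=0$.

For $1\le n\le k$, induction on $n$ gives $E_-F=0$. Then (6.1) gives $n(n-1)F=k(k-1)F$, so $F=0$ if $n<k$. Negative weights follow by complex conjugation. ∎

### 6.3. The eigenspaces are nonzero

We use the Poincaré series of [KK16]. By (6.1), $\psi_k(g)=g'(0)^k$ satisfies $\Box\psi_k=k(k-1)\psi_k$. Also
$$|\psi_k(g)|=\cosh(|g|/2)^{-2k},\qquad |\gamma x\rho(\gamma)^{-1}|\ge(1-\ell)|\gamma|-|x| .$$
Since $\#\{\gamma\in\Lambda:|\gamma|\le R\}=O(e^R)$ and $k(1-\ell)>1$ for $k\ge2$, the series
$$\Psi_k(x)=\sum_{\gamma\in\Lambda}\psi_k(\gamma x\rho(\gamma)^{-1})$$
converges locally uniformly. It defines a continuous weak eigenfunction on $M$.

For $\gamma\neq e$ we have $|\gamma\rho(\gamma)^{-1}|\ge(1-\ell)|\gamma|>0$. Dominated convergence gives $\Psi_k(e)\to1$ as $k\to\infty$. So $\Psi_k\ne0$ for large $k$.

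### 6.4. Smooth eigenfunctions vanish

Let $k\ge2$, and let $v\in C^\infty(M)$ satisfy $\Box v=k(k-1)v$.

**Step 1: a holomorphic kernel.** Define
$$V(g,b)=\frac1{2\pi}\int_0^{2\pi}v(gR_\vartheta\bar b^{-1})\,e^{-ik\vartheta}\,d\vartheta .$$
Since $\overline{R_\alpha}=R_{-\alpha}$, this function has weight $k$ in each variable. It is bounded, and in each variable it is an eigenfunction of $\Box$ with eigenvalue $k(k-1)$. By Lemma 10,
$$V(g,b)=g'(0)^k\,b'(0)^k\,\mathcal K(g(0),b(0))$$
with $\mathcal K$ holomorphic on $\mathbb D^2$. The identity $V(\gamma g,\sigma_\gamma b)=V(g,b)$ becomes
$$\mathcal K(\gamma z,\sigma_\gamma\zeta)\,\gamma'(z)^k\,\sigma_\gamma'(\zeta)^k=\mathcal K(z,\zeta).\tag{6.2}$$

**Step 2: every derivative $\partial_\zeta^j\mathcal K$ is bounded on $Q\times\mathbb D$, for each compact $Q\subset\mathbb D$.** Write $x\in X$ as $\gamma x_0\rho(\gamma)^{-1}$ with $x_0$ in a fixed compact set. Then $|\gamma|\le|x|+|\rho(\gamma)|+C$, so $|\rho(\gamma)|\le\kappa(|x|+C)$.

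We have $v(xR_\alpha)=v\big(x_0\,\rho(\gamma)^{-1}R_\alpha\rho(\gamma)\big)$. Also $\|\mathrm{Ad}(g)\|\le Ce^{|g|}$ for all $g\in X$. Hence, for every $N$,
$$\big|\partial_\alpha^Nv(xR_\alpha)|_{\alpha=0}\big|\le C_N\,e^{\kappa N|x|}.\tag{6.3}$$

Expand $\mathcal K(z,\zeta)=\sum_{n\ge0}c_n(z)\zeta^n$. For $z=g(0)\in Q$, $t\ge0$ and $r=\tanh(t/2)$, the two expressions for $V(g,R_\alpha a_t)$ give
$$\frac1{2\pi}\int_0^{2\pi}v(gR_\vartheta a_{-t}R_\alpha)e^{-ik\vartheta}d\vartheta=g'(0)^k(1-r^2)^k\sum_{n\ge0}c_n(z)r^ne^{i(n+k)\alpha}.$$
Differentiate $N$ times in $\alpha$, apply (6.3), and take Fourier coefficients. This gives
$$(n+k)^N\,|c_n(z)|\,r^n(1-r^2)^k\le C_{N,Q}\,e^{\kappa Nt}.$$

Choose $r=n/(n+1)$. Then $r^n\ge1/e$, $1-r^2\ge1/(n+1)$ and $e^t=2n+1$. We obtain
$$|c_n(z)|\le C'_{N,Q}\,(n+1)^{k-(1-\kappa)N}.$$
Since $\kappa<1$, the coefficients decay faster than every power of $n$, uniformly on $Q$. This proves Step 2.

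**Step 3: $\mathcal K=0$.** Define holomorphic functions on $\mathbb D^2$ by
$$F_0=(\zeta-f(z))^{2k}\mathcal K,\qquad F_{N+1}=(\zeta-f(z))^2\,\partial_\zeta F_N .$$
By Step 2, each $F_N$ is bounded on $Q\times\mathbb D$ for compact $Q$.

Every Möbius map $b$ satisfies $(b(\zeta)-b(\xi))^2=b'(\zeta)b'(\xi)(\zeta-\xi)^2$. Together with (6.2), this gives by induction
$$F_N(\gamma z,\sigma_\gamma\zeta)=\sigma_\gamma'(f(z))^{k+N}\,\gamma'(z)^{-k}\,F_N(z,\zeta).$$
Put
$$q(z)=k\log(1-|z|^2)-(k+N)\log(1-|f(z)|^2).$$
Since $1-|b(z)|^2=|b'(z)|(1-|z|^2)$ for $b\in X$, the function $e^{q(z)}|F_N(z,\zeta)|$ is invariant under all $(\gamma,\sigma_\gamma)$. As $\Sigma$ is compact, it is bounded on $\mathbb D^2$.

A direct computation gives
$$\Delta q=-k+(k+N)\,\frac{|f'(z)|^2(1-|z|^2)^2}{(1-|f(z)|^2)^2}.$$
This function descends to $\Sigma$. Since $f$ is nonconstant, we can fix $N$ so large that its mean $c$ over $\Sigma$ is positive. Solving a Poisson equation on $\Sigma$, we add a smooth $\Lambda$-invariant function to $q$ so that $\Delta q=c$. The function $e^q|F_N|$ remains bounded.

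Now $q+c\log(1-|z|^2)$ is harmonic. So the mean of $q$ over $|z|=r$ tends to $+\infty$ as $r\to1$. Suppose $F_N(\cdot,\zeta)\not\equiv0$ for some $\zeta$. The means of $\log|F_N(\cdot,\zeta)|$ over these circles are finite and nondecreasing, by subharmonicity. Then $q+\log|F_N(\cdot,\zeta)|$ is unbounded above, a contradiction.

Hence $F_N=0$. If $F_{j+1}=0$, then $F_j$ is independent of $\zeta$; it vanishes at $\zeta=f(z)$, so $F_j=0$. Descending induction gives $\mathcal K=0$.

**Step 4: $v=0$.** Let $v_n$ be the weight $n$ component of $v$ on $X$. By Lemma 10, $v_n=0$ for $|n|<k$.

The identity $V=0$ says that every right translate of $v$ has zero weight $k$ component. Differentiating, the same holds for $E_-^{n-k}v$ when $n\ge k$. That is, $E_-^{n-k}v_n=0$. By (6.1), $E_-$ is injective on eigenfunctions of eigenvalue $k(k-1)$ in each weight greater than $k$. Hence $v_n=0$ for $n\ge k$.

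Applying the whole argument to $\bar v$ gives $v_n=0$ for $n\le-k$. So $v=0$, and Theorem 3 is proved. ∎

## 7. Proof of Theorem 4

We use Goldman's deformations [Go]. Let $u:\Lambda\to\mathbb R$ be a nonzero homomorphism. Choose a smooth $h:\mathbb D\to\mathbb R$ with $h\circ\gamma=h+u(\gamma)$. For $\varepsilon\|dh\|_\infty<1$, §5 applies to
$$\rho(\gamma)=a_{\varepsilon u(\gamma)},\qquad f_\rho(z)=a_{\varepsilon h(z)}(0).$$
Let $M_\varepsilon=M_\rho$. Fix such an $\varepsilon>0$ and absorb it into $u$ and $h$, so that $\ell=\|dh\|_\infty<1$. Write $M=M_\varepsilon$.

**Step 1: solutions with varying mass.** The operators $-e^{-ish}\Delta e^{ish}$, for $s\in\mathbb R$, descend to self-adjoint elliptic operators on $\Sigma$. They depend polynomially on $s$ and have the same principal part. At $s=0$ the eigenvalue $0$ is simple.

For small $|s|$, analytic perturbation theory gives a real analytic $\lambda(s)$ with $\lambda(0)=0$, and functions $\phi_s=e^{ish}\varphi_s$ satisfying
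$$\Delta\phi_s=-\lambda(s)\phi_s,\qquad \phi_s\circ\gamma=e^{isu(\gamma)}\phi_s,\qquad \int_{\Lambda\backslash X}|\phi_s(g(0))|^2dg=1 .$$
Here $\varphi_s(z)$ is $\Lambda$-invariant and smooth in $(s,z)$.

We have $\lambda(s)\ge0$. Equality forces $\phi_s$ to be constant, hence $e^{isu}\equiv1$, which is false for small $s\ne0$. By analyticity there is an interval $I=(0,s_1)$ on which $\lambda'>0$ and $0<\lambda<1/4$. Put $\delta=\lambda(s_1)$. Changing $\varepsilon$ only rescales $s$, so $\delta$ can be chosen independently of $\varepsilon$.

**Step 2: superposition over the mass.** For $\eta\in C_c^\infty(I)$ define
$$F_\eta(g,t)=\int_I\eta(s)e^{-ist}\phi_s(g(0))\,ds,\qquad (J\eta)(x)=\int_{\mathbb R}F_\eta(xa_t,t)\,dt .$$
Two integrations by parts in $s$ give $|F_\eta(g,t)|\le C(1+|t-h(g(0))|)^{-2}$. Moreover,
$$|t-h(xa_t(0))|\ge(1-\ell)|t|-|h(x(0))| .$$
So the integral defining $J\eta$ converges absolutely and locally uniformly.

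Since $F_\eta(\gamma g,t+u(\gamma))=F_\eta(g,t)$, we have $J\eta(\gamma xa_{-u(\gamma)})=J\eta(x)$. Thus $J\eta\in C(M)$. As $\Box$ commutes with right translations,
$$\Box J\eta=-J(\lambda\eta)\quad\text{in the sense of distributions.}\tag{7.1}$$

**Step 3: the norm of a packet.** The measure-preserving map $(x,t)\mapsto(xa_t,t)$ of $X\times\mathbb R$ conjugates the action $(x,t)\mapsto(\gamma xa_{-u(\gamma)},t+u(\gamma))$ to the action $(g,t)\mapsto(\gamma g,t+u(\gamma))$. Expanding $|J\eta|^2$ and changing fundamental domains therefore gives the absolutely convergent integral
$$\|J\eta\|^2_{L^2(M)}=\int_{\mathbb R}\int_{\Lambda\backslash X}\int_{\mathbb R}F_\eta(ga_r,t+r)\,\overline{F_\eta(g,t)}\,dt\,dg\,dr .$$

Apply Plancherel's theorem in $t$. Then replace $g$ by $gR_\vartheta$, average over $\vartheta$, and use the mean value property of $\phi_s$. The result is
$$\|J\eta\|^2_{L^2(M)}=2\pi\int_{\mathbb R}\int_I|\eta(s)|^2e^{-isr}\,\Phi_{\lambda(s)}(r)\,ds\,dr,$$
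where $\Phi_\lambda$ is the spherical function of $\mathbb D$ with eigenvalue $-\lambda$.

Write $\lambda=\alpha(1-\alpha)$ with $0<\alpha<1/2$. The Poisson integral formula and the substitution $y=\pm e^\xi$ give
$$\Phi_\lambda(r)=\frac1\pi\int_{\mathbb R}\Big(\frac{e^r(1+y^2)}{e^{2r}+y^2}\Big)^{\alpha}\frac{dy}{1+y^2}=\frac1\pi\int_{\mathbb R}\frac{d\xi}{\cosh^{\alpha}(r-\xi)\,\cosh^{1-\alpha}\xi}.$$
For $\beta>0$, the beta integral gives
$$\int_{\mathbb R}\frac{e^{-isr}}{\cosh^\beta r}\,dr=\frac{2^{\beta-1}}{\Gamma(\beta)}\Big|\Gamma\Big(\frac{\beta+is}2\Big)\Big|^2>0 .$$
Hence $\Phi_\lambda$ is integrable, locally uniformly in $\lambda\in(0,1/4)$, and its Fourier transform is strictly positive. By Fubini's theorem,
$$\|J\eta\|_{L^2(M)}^2=\int_I|\eta(s)|^2p(s)\,ds$$
with $p$ continuous and strictly positive on $I$.

**Step 4: conclusion.** The map $J$ extends to an isometry $L^2(I,p\,ds)\to L^2(M)$. By Theorem 1, the domain of $\overline\Box$ consists of all $v\in L^2(M)$ with $\Box v\in L^2(M)$. So (7.1) extends to $\overline\Box J\eta=-J(\lambda\eta)$ for every $\eta\in L^2(I,p\,ds)$.

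Thus $J$ intertwines the resolvents of $\overline\Box$ and of multiplication by $-\lambda$. The spectral measure of $J\eta$ is therefore the image of $|\eta|^2p\,ds$ under the diffeomorphism $-\lambda:I\to(-\delta,0)$. These measures are absolutely continuous, and their supports cover $(-\delta,0)$. Hence the absolutely continuous spectrum contains $[-\delta,0]$. ∎
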